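\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\H{{\mathbb H}}
\def\d{{\partial}}
\def\eps{\varepsilon}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Rm}{Rm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Energy-critical NLS in nonpositive curvature]{On the energy-critical NLS: from Euclidean space to Cartan--Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the defocusing quintic Schr\"odinger equation is globally well-posed in the energy space on every three-dimensional Cartan--Hadamard manifold with bounded geometry. No symmetry, pinching or asymptotic behavior of the metric is assumed. On a class of manifolds which includes the known interpolations between Euclidean and hyperbolic space, we also obtain asymptotic completeness, for large and non-radial data. The main tools are linear and bilinear Strichartz estimates with no loss of derivatives. They hold on Cartan--Hadamard manifolds with bounded geometry of any dimension $n\ge3$, and follow from the convexity of the distance, without any parametrix.
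\end{abstract}
\maketitle

\section{Introduction}

On a three-dimensional Riemannian manifold $M$, the defocusing equation
\begin{equation}\label{nls}
i\d_tu+\Delta u=|u|^4u,\quad x\in M\quad;\quad u_{\mid t=0}=u_0\in H^1(M),
\end{equation}
is energy-critical. The Euclidean case was settled in \cite{CKSTT}, after the radial result of \cite{Bo99}: for every datum in $\dot H^1(\R^3)$ there is a unique global solution $U\in C(\R;\dot H^1)$ such that
\begin{equation}\label{euclid}
\nabla U\in L^p(\R;L^q(\R^3))\quad\text{whenever }\ \frac2p+\frac3q=\frac32,\quad p\ge2 .
\end{equation}
Global existence has since been transferred to other geometries, one at a time: $\H^3$ in \cite{IPS} (see \cite{ZZZ} for higher dimensions), the torus in \cite{IP}, the sphere in \cite{PTW}. Compactly supported perturbations of the Euclidean metric are studied in \cite{Jao}, where scattering is obtained for small perturbations. Each of these works uses precise information on the free group, coming from Fourier analysis or from a model at infinity.

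Nonpositive curvature is expected to favor dispersion. On $\H^n$ this is confirmed by the results of \cite{BCS,BCD,IS,AP}, and for radial solutions on rotationally symmetric manifolds by those of \cite{BD,BCD}. In this paper we prove that, for global existence, the sign of the curvature is enough.

Throughout, $M$ is a Cartan--Hadamard manifold (complete, simply connected, with nonpositive sectional curvature) with bounded geometry: the curvature tensor $\Rm$ and each of its covariant derivatives are bounded.

\begin{theorem}\label{theo:GWP}
Let $\dim M=3$. For every $u_0\in H^1(M)$, \eqref{nls} has a unique solution $u\in C(\R;H^1(M))$ such that $|u|^4u\in L^1_{\rm loc}(\R;H^1(M))$. It depends continuously on $u_0$, locally uniformly in time, and
\[
\sup_{T\in\R}\big\||u|^4u\big\|_{L^1([T,T+1];H^1)}\le C\big(M,\|u_0\|_{H^1}\big).
\]
\end{theorem}

\begin{remark}
The theorem applies to the universal cover of every compact $3$-manifold of nonpositive curvature. The curvature need not have a limit at infinity, and flat and negatively curved regions may alternate. In this generality scattering is false; see Remark~\ref{rem:standing}.
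\end{remark}

We next turn to large time behavior, on the intermediary manifolds considered by Banica, Carles and Duyckaerts.

\begin{notation}
For $k\ge1$, $M_k^n$ is $\R^n$ with the metric $dr^2+\phi(r)^2d\omega^2$, where $d\omega^2$ is the round metric and
\[
\phi(r)=\sum_{j=0}^k\frac{r^{2j+1}}{(2j+1)!}.
\]
On a general $M$, we write $d$ for the distance, fix a point $O$, and set $r=d(O,\cdot)$ and $\ell=(1+r^2)^{1/2}$.
\end{notation}

In \cite{BCD}, asymptotic completeness is proved on $M_k^n$ for $n\ge4$, radial data and a range of energy-subcritical powers. Here we treat $n=3$, the critical power, and arbitrary data. The symmetry of the manifold is not needed either. We say that $M$ satisfies (H) if $\dim M=3$ and:
\begin{itemize}
\item the sectional curvatures are at most $-c\,\ell^{-2}$ for some $c>0$, and $|\nabla^j\Rm|\le C_j\ell^{-2-j}$ for all $j\ge0$;
\item there is a convex function $b$ such that $b-r$ is smooth, with bounded derivatives of orders $1$ to $4$, and $-\Delta^2b\ge c\,\ell^{-3}$ on $M\setminus\{O\}$.
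\end{itemize}

\begin{theorem}\label{theo:CA}
Assume that $M$ satisfies {\rm(H)}. For every $u_0\in H^1(M)$, the solution to \eqref{nls} obeys $\||u|^4u\|_{L^1(\R;H^1)}\le C(M,\|u_0\|_{H^1})$, and there are $u_\pm\in H^1(M)$ such that
\[
\big\|u(t)-e^{it\Delta}u_\pm\big\|_{H^1(M)}\longrightarrow0\quad\text{as }t\to\pm\infty.
\]
The maps $u_0\mapsto u_\pm$ are bijections of $H^1(M)$.
\end{theorem}

\begin{corollary}\label{cor:Mk}
For every $k\ge1$, the scattering operator $u_-\mapsto u_+$ of \eqref{nls} on $M_k^3$ is a bijection of the whole space $H^1(M_k^3)$.
\end{corollary}

Both theorems rest on the following estimates for the free dynamics. We say that $f$ has \emph{frequency at most $N$} if its spectral support for $\sqrt{-\Delta}$ lies in $[0,2N]$.

\begin{theorem}\label{theo:Str}
Let $n=\dim M\ge3$, $1\le K\le N$ and $|I|\le1$. If $f$ has frequency at most $N$ and $g$ has frequency at most $K$, then
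\begin{align}
\|e^{it\Delta}f\|_{L^4(I\times M)}&\lesssim N^{\frac{n-2}4}\|f\|_{L^2},\label{L4}\\
\big\|(e^{it\Delta}g)\,\nabla e^{it\Delta}f\big\|_{L^2(I\times M)}&\lesssim K^{\frac{n-1}2}N^{\frac12}\|f\|_{L^2}\|g\|_{L^2}.\label{bil}
\end{align}
Under {\rm(H)}, these estimates hold with $I=\R$.
\end{theorem}

\begin{remark}
The exponents are the Euclidean ones; on $\R^n$, \eqref{bil} is Bourgain's bilinear estimate \cite{Bo98}. On a general manifold, Strichartz estimates hold without loss on intervals of length $1/N$ \cite{BGT}. For nonpositive curvature and bounded geometry, the best general result that we know of gains a logarithm \cite{HSTZ}; it does not assume simple connectedness. Such bounds do not give a local theory for \eqref{nls} in $H^1$, even for small data.
\end{remark}

Theorem~\ref{theo:Str} comes from the interaction Morawetz identity of \cite{CKSTTCPAM}. This identity was used on manifolds in \cite{HTW,BCS}, and as a source of bilinear estimates in \cite{PV}. Its natural weight $d(x,y)$ is convex, but we have no bound on $\Delta_x^2d$ at large distance. We smooth $d$ at a scale $\eps$ by the Riemannian convolution of \cite{GW}. The fourth derivatives are then $O(\eps^{-2})$, and convexity is lost only by $O(\eps^2)$. At frequency $N$ the total error is $\eps^{-2}+\eps^2N^2$ per unit time. For $\eps\approx N^{-1/2}$, this is the size of the Morawetz action itself.

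The nonlinear argument is an induction on the energy \cite{Bo99,KM}, in which Euclidean solutions are transplanted to $M$ as in \cite{IPS,IP,Jao}. As in those papers, one must show that a concentrated wave does not refocus. We deduce this from convexity too.

Morawetz inequalities are collected in \S\ref{sec:Mor}, and Theorem~\ref{theo:Str} is derived from them in \S\ref{sec:Str}. Theorem~\ref{theo:GWP} is the subject of \S\ref{sec:GWP}, and Theorem~\ref{theo:CA} that of \S\ref{sec:CA}. The absence of refocusing is proved in \S\ref{sec:free}. Implicit constants may depend on $M$.

\section{Morawetz inequality}\label{sec:Mor}

We begin with some standard geometric facts. The function $d$ is convex on $M\times M$ and smooth off the diagonal. The second variation formula bounds $\nabla^2(d^2/2)$ from below by $|\zeta'-\Pi\zeta''|^2$, where $\Pi$ is parallel transport. Thus, for complex tangent vectors $\zeta=(\zeta',\zeta'')$,
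\begin{equation}\label{hess}
\nabla^2(d^2/2)(\zeta,\bar\zeta)\ge\tfrac12|\zeta'|^2-|\zeta''|^2 .
\end{equation}
On $\{d\ge1\}$ the form $\nabla^2d$ is bounded, since it is nonnegative and its diagonal blocks are bounded by Hessian comparison. All derivatives of $d^2$ are bounded on $\{d\le4\}$.

In normal coordinates centered at $y$, $\Delta_xd=(n-1+q)/d$, where $q$ is smooth and $O(d^2)$. Hence, on $\{d\le2\}$,
\begin{equation}\label{near}
-\Delta_x^2d=O(1/d)+\begin{cases}8\pi\delta_{x=y}&\text{if }n=3,\\(n-1)(n-3)d^{-3}&\text{if }n\ge4.\end{cases}
\end{equation}
Finally, $\Delta_xd\ge(n-1)/d$ gives Hardy's inequality $\|f/d(\cdot,y)\|_{L^2}\lesssim\|\nabla f\|_{L^2}$.

The weights used below are smooth, except for a singularity of the form $d$ at one point of $M$, or on the diagonal of $M\times M$. Away from it, their first and second derivatives are bounded, and so are their third and fourth derivatives in each variable separately. We write $J_u=\IM(\bar u\nabla u)$.

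\begin{lemma}[Virial inequalities]
Let $u,v$ solve the free equation or, if $n=3$, equation \eqref{nls}. In the nonlinear case, assume that the weight $a$ is convex. For a weight on $M$,
\begin{equation}\label{vir1}
\frac{d}{dt}\int\nabla a\cdot J_u\ge2\int\nabla^2a(\nabla u,\nabla\bar u)-\frac12\int(\Delta^2a)|u|^2 .
\end{equation}
For a weight on $M\times M$, with $u=u(t,x)$ and $v=v(t,y)$,
\begin{multline}\label{vir2}
\frac d{dt}\iint\big(\nabla_xa\cdot J_u|v|^2+\nabla_ya\cdot J_v|u|^2\big)\\
\ge\sum_\pm\iint\nabla^2a(\zeta_\pm,\bar\zeta_\pm)-\frac12\iint(\Delta_x^2a+\Delta_y^2a)|u|^2|v|^2,
\end{multline}
where $\zeta_+=(v\nabla u,u\nabla v)$ and $\zeta_-=(\bar v\nabla u,-u\nabla\bar v)$.
\end{lemma}

\begin{proof}
The usual virial computation gives \eqref{vir1}. The omitted term is $\frac23\int\Delta a\,|u|^6$ in the nonlinear case, and zero otherwise. Apply \eqref{vir1} in each variable, and use $\d_t|u|^2=-2\operatorname{div}J_u$. The terms containing second derivatives of $a$ are
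\[
2a_{xx}(\nabla u,\nabla\bar u)|v|^2+2a_{yy}(\nabla v,\nabla\bar v)|u|^2+4a_{xy}(J_u,J_v),
\]
and this equals $\sum_\pm\nabla^2a(\zeta_\pm,\bar\zeta_\pm)$.
\end{proof}

Note that $\Delta_x\Delta_ya$ does not appear. We use these inequalities after integration in time. For $H^1$ solutions they are justified by a spectral truncation: the source terms converge because $|u|^4u\in L^1_{\rm loc}H^1$, and the singular terms have a good sign.

\begin{lemma}[Smoothing the distance]\label{lem:smooth}
For $0<\eps\le1/2$, there is a function $d_\eps$ on $M\times M$, equal to $d$ on $\{d\le2\}$, such that on $\{d\ge2\}$
\[
|\nabla(d_\eps-d)|\le C\eps,\qquad\nabla^2d_\eps\ge-C\eps^2,\qquad|\nabla^jd_\eps|\le C\eps^{2-j}\quad(2\le j\le4).
\]
\end{lemma}

\begin{proof}
Let $\theta$ be a smooth radial probability density on $\R^{2n}$, supported in the unit ball. For $z\in M\times M$ with $d(z)\ge2$, set
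\[
S(z)=\int_{T_z(M\times M)}d(\exp_z\eps w)\,\theta(w)\,dw .
\]
Only points with $d\ge1$ are involved, and there $\nabla d$ and $\nabla^2d$ are bounded.

In normal coordinates and an orthonormal frame, the integrand is $d(\Phi(z,\eps w))\theta(w)$, where $\Phi$ is uniformly smooth and $\Phi(z,0)=z$. Differentiating under the integral gives $\nabla S=\nabla d+O(\eps)$ and $\nabla^2S=O(1)$. In the formula for the second derivatives, take $\Phi(z,\eps w)$ as the new variable of integration. Further derivatives then fall on a smooth kernel, and each costs $C\eps^{-1}$.

For the lower bound, let $\gamma$ be a unit speed geodesic with $\gamma(0)=z$. Extend $w$ by parallel transport, and put $\gamma_w(s)=\exp_{\gamma(s)}\eps w(s)$. The acceleration of $\gamma_w$ at $s=0$, transported back to $z$, is a uniformly smooth function of $\eps w$ which vanishes at $0$. It therefore equals $\eps Lw+O(\eps^2)$, with $L$ linear. Since $d$ is convex and $\nabla d$ is Lipschitz,
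\[
(d\circ\gamma_w)''(0)\ge\langle\nabla d,\nabla_s\dot\gamma_w\rangle_{\mid s=0}=\eps\langle\nabla d(z),Lw\rangle+O(\eps^2).
\]
The first term is odd in $w$, so $(S\circ\gamma)''(0)\ge-C\eps^2$.

On $\{2\le d\le3\}$, Taylor's formula and the same parity argument give $S-d=O(\eps^2)$ in $C^4$. We take $d_\eps=d+\chi(d)(S-d)$, where $\chi$ is smooth, vanishes on $[0,2]$, and equals $1$ on $[3,\infty)$.
\end{proof}

Under (H), no smoothing is needed.

\begin{lemma}\label{lem:dist}
Assume {\rm(H)}. If $d(x,y)\ge\ell(y)/4$, then $|\nabla_x^jd|\lesssim\ell(x)^{1-j}$ for $1\le j\le4$. On all of $M\times M$,
\begin{equation}\label{bilap}
-\Delta_x^2d=8\pi\delta_{x=y}+O(\mathcal E),\qquad\mathcal E(x,y)=\frac1{\ell(x)^2d(x,y)}+\frac1{\ell(x)^3}.
\end{equation}
\end{lemma}

\begin{proof}
After division of lengths by $\ell(y)$, the ball $B(y,\ell(y)/2)$ has uniformly bounded geometry. In this ball both claims follow by scaling, using \eqref{near}. It remains to prove the derivative bounds along a unit speed geodesic $\gamma$ issued from $y$, for $s\ge s_1=\ell(y)/4$.

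Write $\ell(s)=\ell(\gamma(s))$, and note that $\ell(s)\lesssim s$ for $s\ge s_1$. Let $T_j=\nabla_x^jd$, and let $A\ge0$ be the restriction of $T_2$ to $\dot\gamma^\perp$. By the Riccati equation and (H),
\[
c\,\ell^{-2}\le A'+A^2\le C\ell^{-2}.
\]
Comparison on an interval of length $c\,\ell(s)$ ending at $s$ shows that the eigenvalues of $A(s)$ are comparable to $1/\ell(s)$. This proves the case $j=2$. The smallest eigenvalue $\lambda$ satisfies $\lambda'\ge-\lambda^2$, so $\lambda(s')\ge(s'-s+C\ell(s))^{-1}$ for $s'\ge s$. Consequently,
\begin{equation}\label{damp}
\exp\Big(-\int_s^{s'}\lambda\Big)\lesssim\min\Big(1,\frac{\ell(s)}{\ell(s')}\Big).
\end{equation}

Let $j\in\{3,4\}$, and assume the bounds of lower order. The Ricci identities show that $T_j$ is symmetric up to $O(\ell^{1-j})$. Differentiating $|\nabla_xd|^2=1$ a total of $j-1$ times shows that every component of $T_j$ with an entry $\dot\gamma$ is $O(\ell^{1-j})$. Differentiating once more and commuting derivatives, we find that the restriction $T_j^\perp$ to $\dot\gamma^\perp$ satisfies
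\[
(T_j^\perp)'+\sum_{i=1}^jA_{(i)}T_j^\perp=O(\ell^{-j}),
\]
where $A_{(i)}$ acts on the $i$-th entry. Indeed, the right hand side consists of contractions of $\nabla^i\Rm$ with $T_{j-1-i}$, of $A$ with the symmetry defect of $T_j$ and, if $j=4$, of $T_3$ with itself.

Thus $|T_j^\perp|'\le-j\lambda|T_j^\perp|+C\ell^{-j}$. By \eqref{damp} and the bound at $s_1$,
\[
|T_j^\perp(s')|\lesssim\ell(s')^{1-j}+\int_{s_1}^{s'}\max\big(\ell(s),\ell(s')\big)^{-j}ds\lesssim\ell(s')^{1-j}.
\]
The last step holds because a geodesic spends a length at most $2R$ in $\{r\le R\}$.
\end{proof}

For $0<\beta\le1/4$, apply Schur's test on $\{d\le\beta\ell(x)\}$, where balls have Euclidean volume up to constants. This gives
\begin{equation}\label{schur}
\iint\mathcal E\,|f(x)|^2|g(y)|^2\lesssim\beta^2\|f\|_{L^4}^2\|g\|_{L^4}^2+\frac1\beta\|g\|_{L^2}^2\int\frac{|f|^2}{\ell^3}.
\end{equation}

\begin{lemma}[Morawetz inequalities under (H)]
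Assume {\rm(H)}. Let $u$ solve the free equation or \eqref{nls} on an interval $I$, and set $Q=\sup_I\|u\|_{L^2}\|\nabla u\|_{L^2}$. Then
\begin{gather}
\int_I\int_M\frac{|u|^2+|\nabla u|^2}{\ell^3}+\sup_{R\ge1}\frac1R\int_I\int_{r\le R}|\nabla u|^2\lesssim Q,\label{mor1}\\
\int_I\int_M|u|^4\lesssim Q\,\|u\|_{L^\infty L^2}^2.\label{mor2}
\end{gather}
\end{lemma}

\begin{proof}
We may assume that $I$ is compact. With $a=b$, \eqref{vir1} bounds the integral of $\ell^{-3}|u|^2$. Fix a smooth, even, convex function $h$ such that
\begin{equation}\label{h}
h'(s)=s/2\ \text{ on }[0,1],\qquad h(s)=s\ \text{ on }[2,\infty).
\end{equation}
The weight $Rh(r/R)$ is convex, and its Hessian is at least $1/(2R)$ on $\{r\le R\}$. By Lemma~\ref{lem:dist}, its bilaplacian is $O(\ell^{-3})$, uniformly in $R\ge1$. So \eqref{vir1} bounds the supremum in \eqref{mor1}. A dyadic sum then bounds the integral of $\ell^{-3}|\nabla u|^2$.

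For \eqref{mor2}, use \eqref{vir2} with $a=d$ and $v=u$. By \eqref{bilap}, the main term is $8\pi\int|u|^4$. By \eqref{schur} with $\beta$ small, one part of the error is absorbed, and the other is controlled by \eqref{mor1}.
\end{proof}

\section{Strichartz estimates}\label{sec:Str}

Fix an even Schwartz function $\sigma$, positive on $[-2,2]$, whose Fourier transform is supported in $[-1,1]$. By finite propagation speed and local elliptic estimates \cite{CGT}, for $N\ge1$ the kernel of $\sigma(\sqrt{-\Delta}/N)$ is supported in $\{d\le1/N\}$, and its derivatives of order $j$ are $O(N^{n+j})$.

If $f$ has frequency at most $N$, we can write $f=\sigma(\sqrt{-\Delta}/N)\tilde f$. Here $\tilde f$ also has frequency at most $N$, and $\|\tilde f\|_{L^2}\lesssim\|f\|_{L^2}$. Thus
\begin{equation}\label{repro}
|f(x)|^2+N^{-2}|\nabla f(x)|^2\lesssim N^n\int_{B(x,1/N)}|\tilde f|^2 .
\end{equation}
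The map $f\mapsto\tilde f$ commutes with $e^{it\Delta}$.

\begin{proof}[Proof of Theorem~\ref{theo:Str}]
Let $u=e^{it\Delta}f$ and $v=e^{it\Delta}g$, with $\|f\|_{L^2}=\|g\|_{L^2}=1$. If $|I|\le1$, set $D=d_\eps$ with $\eps=N^{-1/2}/2$. For the global statement under (H), set $D=d$. For any $K\ge1$, define
\[
B_K(u,v)=K^3\int_I\iint_{d\le2/K}|u(t,x)|^2|v(t,y)|^2 .
\]

\emph{Step 1.} We claim that
\begin{equation}\label{BK}
B_K(u,u)\lesssim N\quad\text{for all }K\ge1.
\end{equation}
Suppose $|I|\le1$, and use \eqref{vir2} with $a=D$ and $v=u$. The quantity being differentiated is $O(N)$. By Lemma~\ref{lem:smooth}, \eqref{near} and Hardy's inequality, the terms without a good sign contribute at most
\[
C(\eps^2N^2+\eps^{-2}+N)\lesssim N .
\]
We obtain $\int_I\int|u|^4\lesssim N$ if $n=3$, and $\int_I\iint_{d\le2}d^{-3}|u(x)|^2|u(y)|^2\lesssim N$ if $n\ge4$. Under (H), the first bound holds on $\R$ by \eqref{mor2}. Each bound implies \eqref{BK}, the first one by Schur's test.

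By \eqref{repro}, $\|u\|_{L^4}^4\lesssim N^{n-3}B_N(\tilde u,\tilde u)\lesssim N^{n-2}$. This is \eqref{L4}.

\emph{Step 2.} Write $v=\sigma(\sqrt{-\Delta}/K)v_1$ and $v_1=\sigma(\sqrt{-\Delta}/K)v_2$. Cover $M$ by balls of radius $1/K$ whose centers are $1/K$-separated. The Cauchy--Schwarz inequality and \eqref{BK} give
\begin{equation}\label{BK2}
B_K(u,v_i)\lesssim B_K(u,u)^{1/2}B_K(v_i,v_i)^{1/2}\lesssim(NK)^{1/2}\le N,\quad i=1,2.
\end{equation}
Apply \eqref{vir2} to $u$ and $v_1$, with the weight $a=K^{-1}h(Kd)+D-d$, where $h$ is as in \eqref{h}.

On $\{d\ge2/K\}$ we have $a=D$, and the terms without a good sign contribute $O(N)$. For $|I|\le1$ this is as in Step 1. Under (H) it follows from \eqref{schur}, \eqref{mor1} and \eqref{mor2}.

On $\{d\le2/K\}$, the weight is convex and $|\Delta_x^2a|+|\Delta_y^2a|\lesssim K^3$. The corresponding error is $O(N)$ by \eqref{BK2}. On $\{d\le1/K\}$, moreover, $\nabla^2a=\frac K2\nabla^2(d^2/2)$. Using \eqref{hess}, then \eqref{repro} for $\nabla v_1$, we get
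\begin{align*}
K\int_I\iint_{d\le1/K}|\nabla u(x)|^2|v_1(y)|^2&\lesssim N+K\int_I\iint_{d\le1/K}|u(x)|^2|\nabla v_1(y)|^2\\
&\lesssim N+B_K(u,v_2)\lesssim N .
\end{align*}
A last application of \eqref{repro}, to $v$, yields $\|v\nabla u\|_{L^2}^2\lesssim K^{n-1}N$.
\end{proof}

\section{Global existence in Cartan--Hadamard manifolds}\label{sec:GWP}

From now on $n=3$. We treat two cases together. In the \emph{local case}, all time intervals have length at most $1$. In the \emph{global case}, (H) holds and the intervals are arbitrary. Set
\[
F(u)=|u|^4u,\qquad E(u)=\tfrac12\|u\|_{H^1}^2+\tfrac16\|u\|_{L^6}^6 .
\]

\subsection{The nonlinear estimate}
Let $\varphi\in C_0^\infty((-2,2))$ be even and equal to $1$ on $[-1,1]$. Put $P_1=\varphi(\sqrt{-\Delta})$, and $P_N=\varphi(\sqrt{-\Delta}/N)-\varphi(2\sqrt{-\Delta}/N)$ for dyadic $N\ge2$. We write $u_N=P_Nu$ and define
\begin{gather*}
\|u\|_{X(I)}=\|u\|_{L^\infty(I;H^1)}+\|(i\d_t+\Delta)u\|_{L^1(I;H^1)},\\
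\|u\|_{Z(I)}^8=\sum_NN^{-2}\|u_N\|_{L^8(I;L^\infty)}^8,\qquad\Gamma_Nu=N^{-1/2}|u_N|+N^{-3/2}|\nabla u_N| .
\end{gather*}
The quantity $\|u\|_{Z(I)}^8$ is additive and continuous with respect to $I$. Let $c_N(u)=\|u_N\|_X$. By Minkowski's inequality, $\sum c_N(u)^2\lesssim\|u\|_X^2$.

By Duhamel's formula, an element of $X(I)$ is a superposition of free solutions truncated in time. So Theorem~\ref{theo:Str} and \eqref{repro} give
\begin{equation}\label{lin}
\|\Gamma_Nu\|_{L^\infty L^\infty}+N^{1/2}\|\Gamma_Nu\|_{L^4L^\infty}+N^{5/4}\|\Gamma_Nu\|_{L^4L^4}\lesssim c_N(u).
\end{equation}
For all $K,N$ and $\mathcal A\in\{{\rm Id},\nabla\}$, we also have
\begin{equation}\label{bil2}
\|v_K\,\mathcal Au_N\|_{L^2L^2}\lesssim K^{-1/2}\min\Big(\frac KN,\frac NK\Big)^{1/4}c_K(v)c_N(u).
\end{equation}
This follows from \eqref{bil} if $K\le N$ and $\mathcal A=\nabla$. In the other cases, estimate both factors in $L^4L^4$.

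Interpolation in \eqref{lin} gives $\|u\|_Z\lesssim\|u\|_X$, and more precisely
\begin{equation}\label{refined}
\|u\|_{Z(I)}^2\lesssim\|u\|_X\sup_N\min\Big(N^{-1/2}\|u_N\|_{L^\infty L^\infty},\,(N^2|I|)^{1/4}\|u\|_X\Big).
\end{equation}
Indeed, the $N$-th term of $\|u\|_Z^8$ is bounded both by $Cc_N^4N^{-2}\|u_N\|_{L^\infty L^\infty}^4$ and by $CN^2|I|c_N^8$.

\begin{lemma}\label{lem:alg}
$(1)$ For $u,v\in X(I)$,
\begin{align*}
\|F(u)\|_{L^1H^1}&\lesssim\|u\|_Z^2\|u\|_X^3,\\
\|F(u)-F(v)\|_{L^1H^1}&\lesssim(\|u\|_Z+\|v\|_Z)(\|u\|_X+\|v\|_X)^3\|u-v\|_X .
\end{align*}
$(2)$ Let $U_m,W_m$ be bounded in $X(I_m)$. Assume that, for every $B\ge1$,
\begin{equation}\label{orth}
\sup_{1/B\le K/K'\le B}\big\|\Gamma_KU_m\cdot\Gamma_{K'}W_m\big\|_{L^\infty(I_m\times M)}\longrightarrow0 .
\end{equation}
Then $\|F(U_m+W_m)-F(U_m)-F(W_m)\|_{L^1(I_m;H^1)}\to0$.
\end{lemma}

\begin{proof}
Use the Leibniz rule and decompose each factor. We are led to terms
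\[
\mathcal T=\big\|(\mathcal Au^0_{N_0})u^1_{N_1}u^2_{N_2}u^3_{N_3}u^4_{N_4}\big\|_{L^1L^2},\qquad N_1\ge N_2\ge N_3\ge N_4,
\]
in which complex conjugation plays no role. Estimate the product of the first two factors by \eqref{bil2}, the third factor in $L^4L^\infty$, and the last two in $L^8L^\infty$. If $N_{\min}$ and $N_{\max}$ are the extreme values of the five frequencies, this gives
\begin{equation}\label{T}
\mathcal T\lesssim\Big(\frac{N_{\min}}{N_{\max}}\Big)^{1/4}c_{N_0}(u^0)c_{N_1}(u^1)\|u^2\|_X\|u^3\|_Z\|u^4\|_Z .
\end{equation}
Sum over $N_2,N_3,N_4$, then over $N_0,N_1$ by Schur's test. In the difference estimate, at most one of the two $Z$ norms falls on $u-v$. This proves (1).

In (2), each term contains a factor $U_m$ and a factor $W_m$. By \eqref{T}, the terms with $N_{\max}>BN_{\min}$ contribute $O(B^{-1/8})$. For the others, let $\Gamma^0,\dots,\Gamma^4$ be the five functions $\Gamma_{N_i}u^i$, relabeled so that $\Gamma^0$ comes from $U_m$ and $\Gamma^1$ from $W_m$. Then
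\[
\mathcal T\lesssim N_{\max}^{7/2}\|\Gamma^0\Gamma^1\|_{L^\infty L^\infty}^{1/2}\|\Gamma^0\|_{L^4L^8}^{1/2}\|\Gamma^1\|_{L^4L^8}^{1/2}\prod_{i=2}^4\|\Gamma^i\|_{L^4L^8}.
\]
By \eqref{lin}, $\|\Gamma_Nu\|_{L^4L^8}\lesssim N^{-7/8}c_N(u)$. The sum of these terms is therefore at most $C_B$ times the square root of the quantity in \eqref{orth}. Let $m\to\infty$, then $B\to\infty$.
\end{proof}

By a solution we mean one which belongs to $X(J)$ for every compact subinterval $J$ of its interval of definition. The usual regularization shows that $E$ is conserved.

\begin{lemma}[Local theory]\label{lem:local}
Solutions are unique, and for every $A>0$ the following holds.

$(1)$ There is $\delta_0(A)>0$ such that if $\|u_0\|_{H^1}\le A$, $0\in I$ and $\delta=\|e^{it\Delta}u_0\|_{Z(I)}\le\delta_0$, then the solution exists on $I$, with $\|u\|_X\le2A$ and $\delta/2\le\|u\|_Z\le2\delta$.

$(2)$ A solution with $\|u\|_{L^\infty(I;H^1)}+\|u\|_{Z(I)}\le A$ satisfies $\|u\|_{X(I)}\le C(A)$, and extends beyond the finite endpoints of $I$.

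$(3)$ There is $\eta_0(A)>0$ such that if $\|U\|_{X(I)}\le A$, $0\in I$ and
\[
\eta=\|U(0)-u_0\|_{H^1}+\|(i\d_t+\Delta)U-F(U)\|_{L^1(I;H^1)}\le\eta_0,
\]
then the solution exists on $I$, and $\|u-U\|_{X(I)}\le C(A)\eta$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:alg}, Duhamel's map is a contraction on $\{\|u-e^{it\Delta}u_0\|_X\le\delta^{3/2}\}$, which gives (1). For (2), apply (1) on successive maximal intervals. Each of them, except the last, uses at least $(\delta_0/2)^8$ of $\|u\|_Z^8$, so their number is bounded. For (3), split $I$ into $C(A)$ intervals on which $\|U\|_Z$ is small, and solve for $u-U$ by contraction on each. Uniqueness follows from the difference estimate on short intervals.
\end{proof}

\subsection{Concentrating solutions}
Let $x_m\in M$, and let $N_m\to\infty$ be dyadic. Identify $T_{x_m}M$ isometrically with $\R^3$, and set
\[
R_mf(z)=N_m^{-1/2}f\big(\exp_{x_m}(z/N_m)\big),\qquad\mathsf T_m=R_m^{-1}.
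\]
The rescaled metrics converge smoothly on compact sets to the Euclidean metric. In particular, $\|\mathsf T_m\psi\|_{H^1}\to\|\nabla\psi\|_{L^2}$ for $\psi\in C_0^\infty(\R^3)$.

\begin{lemma}\label{lem:resc}
$(1)$ Let $f_m$ be bounded in $H^1(M)$, with $R_mf_m\to f$ in distributions. Then $f\in\dot H^1(\R^3)$, and $R_me^{is\Delta/N_m^2}f_m\to e^{is\Delta}f$ in distributions for every $s$. For $\lambda\in2^{\mathbb Z}$, $R_mP_{\lambda N_m}f_m$ converges in $C^1_{\rm loc}$ to the Euclidean Littlewood--Paley piece of $f$ at frequency $\lambda$.

$(2)$ Let $(i\d_s+\Delta)V=G$ on $\R\times\R^3$, where $V(0)$ and $G$ are smooth and compactly supported. Let $V_m$ solve
\begin{equation}\label{transplant}
(i\d_t+\Delta)V_m=N_m^2\,\mathsf T_mG(N_m^2t)\quad;\quad V_m(0)=\mathsf T_mV(0).
\end{equation}
Set $e_{m,R}(t)=V_m(t)-\mathsf T_m\big[\varphi(|\cdot|/R)V(N_m^2t)\big]$. For every $S$, on the interval $|t|\le S/N_m^2$,
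\[
\lim_{R\to\infty}\limsup_{m\to\infty}\big(\|e_{m,R}\|_X+N_m\|e_{m,R}\|_{L^\infty L^2}\big)=0 .
\]
\end{lemma}

\begin{proof}
(1) The rescaled free solutions are equicontinuous in time with values in $H^{-1}_{\rm loc}$. Every limit point lies in $L^\infty(\R;\dot H^1)$ and solves the Euclidean free equation with datum $f$, so it equals $e^{is\Delta}f$. Next, $P_{\lambda N_m}=\int\kappa(s)e^{is\Delta/N_m^2}ds$ for a fixed Schwartz function $\kappa$. This gives the last assertion in distributions. The kernel bounds of \S\ref{sec:Str} provide uniform $C^2_{\rm loc}$ bounds, hence convergence in $C^1_{\rm loc}$.

(2) The function $V$ is a Schwartz function of $z$, locally uniformly in $s$. So the errors due to the cutoff vanish as $R\to\infty$. For fixed $R$, the errors due to the metric vanish as $m\to\infty$. We conclude by Duhamel's formula in $L^2$ and in $H^1$.
\end{proof}

We say that a sequence $(K_m,t_m,y_m)$ \emph{escapes} if
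\[
|\log(K_m/N_m)|+N_m^2|t_m|+N_m\,d(x_m,y_m)\longrightarrow\infty .
\]
The next result is proved in \S\ref{sec:free}.

\begin{proposition}[No refocusing]\label{prop:free}
Let $\psi\in C_0^\infty(\R^3)$, and let $(K_m,t_m,y_m)$ escape. In the local case, assume that $t_m\to0$. Then
\[
\Gamma_{K_m}\big(e^{it_m\Delta}\mathsf T_m\psi\big)(y_m)\longrightarrow0 .
\]
\end{proposition}

\subsection{Induction on the energy}
Let $\Lambda(e)$ be the supremum of $\|u\|_{Z(I)}$ over all solutions on compact intervals $I$ with $E(u)\le e$.

\begin{proposition}\label{prop:ind}
In both cases, $\Lambda(e)<\infty$ for every $e$.
\end{proposition}

\begin{proof}
Suppose that $e_c=\sup\{e:\Lambda(e)<\infty\}$ is finite. Take solutions $u_m$ on intervals $I_m$, with $E(u_m)\le e_c+o(1)$ and $\|u_m\|_{Z(I_m)}\to\infty$. Divide $I_m$ into a slowly growing number of pieces, and keep the piece with the largest $Z$ norm. In the local case, we take pieces of equal length, so we may assume $|I_m|\to0$. In the global case, we take pieces of equal $L^4L^4$ norm and use \eqref{mor2}. In both cases,
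\begin{equation}\label{smallL4}
\|u_m\|_{L^4(I_m\times M)}\longrightarrow0 .
\end{equation}

\emph{Step 1: a point of concentration.} By Lemma~\ref{lem:local}(1), there is a subinterval of $I_m$ on which $\|u_m\|_X$ is bounded above and $\|u_m\|_Z$ is bounded below. Apply \eqref{refined} there. After a translation in time, $0\in I_m$ and there are $N_m$, $x_m$ and $c>0$ such that
\begin{equation}\label{bubble}
|P_{N_m}u_m(0,x_m)|\ge cN_m^{1/2},\qquad N_m^2|I_m|\ge c .
\end{equation}

We claim that $N_m\to\infty$. Otherwise, $N_m=N$ along a subsequence. Since $\d_tu_m$ is bounded in $H^{-1}$, we have $|P_Nu_m(t,x_m)|\ge c/2$ on an interval of fixed length. Write $P_N=\sigma(\sqrt{-\Delta}/N)\chi(\sqrt{-\Delta})$, and approximate $\chi$ uniformly by even functions with compactly supported Fourier transform. Finite propagation speed gives $\|P_Nf\|_{L^\infty}\le\eta\|f\|_{L^2}+C_\eta\|f\|_{L^4}$ for every $\eta>0$. This contradicts \eqref{smallL4}.

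Along a subsequence, $R_mu_m(0)$ converges weakly in $H^1_{\rm loc}$ to some $f\in\dot H^1(\R^3)$. By \eqref{bubble} and Lemma~\ref{lem:resc}(1), $f\ne0$. Choose $I'_m=[-\tau_m,\tau_m]\supset I_m$ with $N_m^2\tau_m\to\infty$, and with $\tau_m\to0$ in the local case.

\emph{Step 2: the Euclidean part.} Let $U$ be the Euclidean solution with datum $f$. By Sobolev's and H\"older's inequalities and \eqref{euclid},
\[
\|\nabla F(U)\|_{L^1L^2}\lesssim\|\nabla U\|_{L^5L^{30/11}}^5<\infty .
\]
Take smooth compactly supported $f^j$ and $G^j$, with $f^j\to f$ in $\dot H^1$ and $G^j\to F(U)$ in $L^1\dot H^1$. Let $U^j$ solve the Euclidean linear equation with datum $f^j$ and source $G^j$. The Euclidean Strichartz estimates give $F(U^j)\to F(U)$ in $L^1\dot H^1$.

Let $U^j_m$ be the corresponding solution to \eqref{transplant}, and set $U_m=U_m^{j(m)}$. We let $j(m)\to\infty$ so slowly that $U_m$ is bounded in $X(I'_m)$ and
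\begin{equation}\label{diag}
\lim_{j\to\infty}\limsup_{m\to\infty}\|U_m-U_m^j\|_{X(I'_m)}=0 .
\end{equation}
Apply Proposition~\ref{prop:free} in Duhamel's formula for $U^j_m$. With dominated convergence and \eqref{diag}, we get
\begin{equation}\label{conc}
\Gamma_{K_m}U_m(t_m,y_m)\to0\quad\text{if }t_m\in I'_m\text{ and }(K_m,t_m,y_m)\text{ escapes},
\end{equation}
and likewise along subsequences. We claim that
\begin{equation}\label{approx}
\|(i\d_t+\Delta)U_m-F(U_m)\|_{L^1(I'_m;H^1)}\longrightarrow0 .
\end{equation}
On $|t|\le S/N_m^2$, this follows from \eqref{diag}, Lemma~\ref{lem:resc}(2) and Lemma~\ref{lem:alg}(1), because $F(\mathsf T_m\psi)=N_m^2\mathsf T_mF(\psi)$ and $G^j-F(U^j)\to0$ in $L^1\dot H^1$. On the rest of $I'_m$, each of the two terms tends to zero as $m\to\infty$ and then $S\to\infty$. For the first, this is because $F(U)\in L^1\dot H^1$. For the second, use \eqref{conc}, \eqref{refined} and Lemma~\ref{lem:alg}(1).

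\emph{Step 3: the remainder.} Let $E_0(f)=\frac12\|\nabla f\|_{L^2}^2+\frac16\|f\|_{L^6}^6$ be the Euclidean energy. After rescaling, $E(u_m(0)-\mathsf T_mf^j)-E(u_m(0))$ is an integral over the support of $f^j$. Its integrand is affine in $\nabla R_mu_m(0)$, and has degree at most five in $R_mu_m(0)$. By Rellich's theorem, it tends to $E_0(f-f^j)-E_0(f)$. Hence
\[
\limsup_{m\to\infty}E\big(u_m(0)-U_m(0)\big)\le e_c-E_0(f)<e_c .
\]
By the definition of $e_c$ and Lemma~\ref{lem:local}(2), the solution $W_m$ with datum $u_m(0)-U_m(0)$ exists on $I'_m$ and is bounded in $X(I'_m)$.

The functions $R_mW_m(s/N_m^2)$ are precompact in $C_{\rm loc}(\R;L^5_{\rm loc})$. Any limit point $w$ lies in $L^\infty\dot H^1$ and solves the Euclidean equation, with $w(0)=0$. By Fatou's lemma, $F(w)\in L^1\dot H^1$. So $w$ belongs to the class \eqref{euclid}, and $w=0$ by uniqueness.

By Lemma~\ref{lem:resc}(1), we infer that $\Gamma_{K_m}W_m(t_m,y_m)\to0$ whenever $|\log(K_m/N_m)|$, $N_m^2|t_m|$ and $N_md(x_m,y_m)$ are all bounded. Together with \eqref{conc}, this proves \eqref{orth}.

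\emph{Step 4: conclusion.} The function $U_m+W_m$ is bounded in $X(I'_m)$ and equals $u_m$ at $t=0$. By \eqref{approx} and Lemma~\ref{lem:alg}(2), it solves \eqref{nls} up to an error which tends to zero in $L^1(I'_m;H^1)$. By Lemma~\ref{lem:local}(3), $u_m$ is bounded in $X(I_m)$. This contradicts $\|u_m\|_{Z(I_m)}\to\infty$.
\end{proof}

Theorem~\ref{theo:GWP} follows from the local case of Proposition~\ref{prop:ind}, Lemma~\ref{lem:local} and the conservation of $E$.

\section{Asymptotic completeness in intermediary manifolds}\label{sec:CA}

\begin{proof}[Proof of Theorem~\ref{theo:CA}]
The global case of Proposition~\ref{prop:ind} and Lemma~\ref{lem:local}(2) bound $F(u)$ in $L^1(\R;H^1)$. So $e^{-it\Delta}u(t)$ converges in $H^1$ as $t\to\pm\infty$.

Conversely, let $u_+\in H^1$. For large $T$, the norm $\|e^{it\Delta}u_+\|_{Z([T,\infty))}$ is small. The contraction of Lemma~\ref{lem:local}(1) then solves
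\[
u(t)=e^{it\Delta}u_++i\int_t^\infty e^{i(t-s)\Delta}F(u(s))\,ds
\]
in $X([T,\infty))$, and $u$ extends to $\R$ by Theorem~\ref{theo:GWP}. By Lemma~\ref{lem:alg}(1), two solutions with the same $u_+$ agree for large $t$, hence for all $t$. The case of $u_-$ is symmetric.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Mk}]
We check (H). The sectional curvatures of $M_k^3$ lie between $-\phi''/\phi$ and $-((\phi')^2-1)/\phi^2$. These are negative rational functions of degree $-2$, equal to $-1$ at $r=0$. The Hessian of $r$ is $\phi'/\phi$ times the tangential part of the metric, so each covariant derivative of $\Rm$ gains a factor $\ell^{-1}$.

As computed in \cite[Section~2]{BCD}, for $r>0$ we have $-\Delta^2r=2(\phi'\phi''-\phi\phi''')/\phi^2$, and
\[
\phi'\phi''-\phi\phi'''=\sum_{j=0}^{k-1}\frac{r^{2k+2j+1}}{(2j)!\,(2k)!}\Big(\frac1{2j+1}-\frac1{2k+1}\Big).
\]
Thus $-\Delta^2r$ is positive, and equivalent to $8k(2k+1)r^{-3}$ at infinity. In dimension three it tends to zero as $r\to0$, so we correct the weight there.

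Let $\rho=(r^2+\delta^2)^{1/2}$. This function is smooth and convex, and $\Delta^2\rho=O(\ell^{-3})$. Moreover $-\Delta^2\rho(O)=15\delta^{-3}+O(\delta^{-1})$, which is positive for small $\delta$. Fix such a $\delta$. Then $b=r+\eta\rho$ has the required properties if $\eta>0$ is small enough.
\end{proof}

\begin{remark}\label{rem:standing}
Theorem~\ref{theo:CA} needs some assumption beyond those of Theorem~\ref{theo:GWP}. Consider $dr^2+\phi^2d\omega^2$ on $\R^3$, where $\phi$ is smooth and convex, $\phi=r$ on $[0,4]$, and $\phi''=\phi$ for large $r$. This is a Cartan--Hadamard manifold with bounded geometry. The bottom of the spectrum of $-\Delta$ is at most $\pi^2/16$. The essential spectrum lies in $[1,\infty)$, because $\Delta r\to2$.

For $\pi^2/16<\mu<1$, the functional $\frac12\|\nabla Q\|_{L^2}^2-\frac\mu2\|Q\|_{L^2}^2+\frac16\|Q\|_{L^6}^6$ is therefore coercive and weakly lower semicontinuous on $H^1$, and takes negative values. A minimizer $Q\ne0$ gives a solution $e^{-i\mu t}Q$. If it were asymptotically free, we would have $-\Delta Q=\mu Q$, hence $F(Q)=0$, which is absurd.
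\end{remark}

\section{The free dynamics at small scales}\label{sec:free}

It remains to prove Proposition~\ref{prop:free}. The idea is that, by the Morawetz inequality, a wave emitted from $x_m$ stays outgoing. If it concentrated again, all its momenta would then point in one direction, which is impossible for a nonzero function in $L^2(\R^3)$. We pass to subsequences freely.

\emph{Step 1: reduction.} Since $\|\mathsf T_m\psi\|_{L^2}\lesssim N_m^{-1}$ and $\|\mathsf T_m\psi\|_{H^2}\lesssim N_m$, \eqref{repro} gives
\[
\Gamma_K(e^{it\Delta}\mathsf T_m\psi)\lesssim\min(K/N_m,N_m/K).
\]
So we may assume that $K_m/N_m$ is constant. Let $R'_m$ be defined like $R_m$, with $y_m$ in place of $x_m$. By Lemma~\ref{lem:resc}(1), it suffices to show that $R'_me^{it_m\Delta}\mathsf T_m\psi\to0$ in distributions.

If $N_m^2t_m$ is bounded, then $N_md(x_m,y_m)\to\infty$, and this follows from Lemma~\ref{lem:resc}(2). By time reversal, we may thus assume $N_m^2t_m\to+\infty$.

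By a diagonal extraction, the distributional limit
\[
\mathcal L\psi=\lim_{m\to\infty}R'_me^{it_m\Delta}\mathsf T_m\psi
\]
exists for every $\psi\in C_0^\infty(\R^3)$. By conservation of mass, $\mathcal L$ extends to a linear contraction of $L^2(\R^3)$. By the two parts of Lemma~\ref{lem:resc}, it commutes with $e^{is\Delta}$, hence with the spectral projections of the Euclidean Laplacian. We must show that $\mathcal L=0$.

\emph{Step 2: the wave stays outgoing.} Let $\psi=\Delta\psi_1$ with $\psi_1\in C_0^\infty(\R^3)$. Such functions are dense in $H^1(\R^3)$. Write $N=N_m$ and $\rho=d(x_m,\cdot)$, and set
\[
v=N^{-1}e^{it\Delta}\mathsf T_m\psi_1,\qquad u=\Delta v,\qquad\mathcal M(t)=\int\nabla\rho\cdot J_u .
\]
Then $u(0)-N\mathsf T_m\psi$ is $o(1)$ in $L^2$ and $o(N)$ in $H^1$. We claim that, for every fixed $S>0$,
\begin{equation}\label{mono}
\mathcal M(t_m)\ge\mathcal M(S/N^2)-o(N).
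\end{equation}

In the local case, replace $\rho$ by $d_\eps(\cdot,x_m)$ with $\eps=N^{-1/2}/2$. By Lemma~\ref{lem:smooth}, this changes $\mathcal M$ by $O(N^{1/2})$. By \eqref{vir1}, \eqref{near} and Hardy's inequality, the time derivative of the modified action is at least $-CN$. Since $t_m\to0$, we get \eqref{mono}.

In the global case, we use \eqref{vir1} with $a=\rho$. By \eqref{bilap}, it suffices to show that $\int_\R\int_M\mathcal E(\cdot,x_m)|u|^2=o(N)$. The quantity $Q$ in \eqref{mor1} is $O(N)$ for $u$, and $O(N^{-3})$ for $v$. Hence
\[
\int_\R\int_M\frac{|u|^2}{\ell^3}=-\int_\R\int_M\nabla\Big(\frac{\bar u}{\ell^3}\Big)\cdot\nabla v\lesssim N^{1/2}N^{-3/2}=N^{-1}.
\]
Put $L=\ell(x_m)$. The last bound takes care of the region $\rho\ge L/4$, where $\mathcal E\lesssim\ell^{-3}$. For the other region, let $\Omega=\R\times B(x_m,L/2)$. Hardy's inequality with a cutoff, and \eqref{mor1}, give
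\begin{align*}
\int_\R\int_{\rho\le L/4}\frac{|u|^2}{L^2\rho}&\lesssim L^{-2}\|u\|_{L^2(\Omega)}\big(\|\nabla u\|_{L^2(\Omega)}+L^{-1}\|u\|_{L^2(\Omega)}\big)\\
&\lesssim L^{-2}(L^3/N)^{1/2}(LN)^{1/2}+N^{-1}\lesssim1 .
\end{align*}
This proves \eqref{mono}.

For $w\in H^1(\R^3)$, with the unitary Fourier transform, the large time asymptotics of the Euclidean free group give
\begin{equation}\label{euclout}
\int\frac z{|z|}\cdot J_{e^{is\Delta}w}\,dz\longrightarrow\pm\int|\xi||\hat w|^2d\xi\quad\text{as }s\to\pm\infty .
\end{equation}
Use Lemma~\ref{lem:resc}(2) at time $S/N^2$ in \eqref{mono}, and let $S\to\infty$. We obtain
\[
\liminf_{m\to\infty}N^{-1}\mathcal M(t_m)\ge\int|\xi||\hat\psi|^2d\xi .
\]

\emph{Step 3: conclusion.} Let $\lambda>0$. Expanding the square and using the conservation of $\|u\|_{L^2}$ and $\|\nabla u\|_{L^2}$, we deduce from Step 2 that
\[
\limsup_{m\to\infty}\big\|(N^{-1}\nabla-i\lambda\nabla\rho)u(t_m)\big\|_{L^2}^2\le\int(|\xi|-\lambda)^2|\hat\psi|^2d\xi .
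\]
In the rescaled coordinates centered at $y_m$, the field $\nabla\rho$ converges almost everywhere to a unit vector field $\nu$. If $Nd(x_m,y_m)\to\infty$, then $\nu$ is constant, because $|\nabla^2\rho|\lesssim1+1/\rho$. Otherwise, $\nu=(z-z_0)/|z-z_0|$ for some $z_0$. By weak lower semicontinuity and density,
\begin{equation}\label{out}
\|(\nabla-i\lambda\nu)\mathcal L\psi\|_{L^2}\le\big\|(|\xi|-\lambda)\hat\psi\big\|_{L^2}\qquad\text{for all }\psi\in H^1(\R^3),\ \lambda>0 .
\end{equation}
If $\nu$ is not constant, replace $\psi$ by $e^{is\Delta}\psi$ in \eqref{out}, and let $s\to-\infty$ using \eqref{euclout}. In both cases we arrive at
\[
\big\|(\xi-\lambda\omega(\xi))\widehat{\mathcal L\psi}\big\|_{L^2}\le\big\|(|\xi|-\lambda)\hat\psi\big\|_{L^2},
\]
where $\omega(\xi)=\nu$ in the first case, and $\omega(\xi)=-\xi/|\xi|$ in the second.

Apply this to the part of $\psi$ with frequencies in $\{(j-1)\delta\le|\xi|<j\delta\}$, taking $\lambda=j\delta$. Since $\mathcal L$ commutes with these projections, summing the squares over $j\ge1$ gives
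\[
\big\|(\xi-|\xi|\omega(\xi))\widehat{\mathcal L\psi}\big\|_{L^2}\le2\delta\|\psi\|_{L^2}.
\]
Let $\delta\to0$. As $\xi\ne|\xi|\omega(\xi)$ almost everywhere, $\mathcal L\psi=0$. This proves Proposition~\ref{prop:free}.

\begin{remark}
Theorem~\ref{theo:Str} holds in every dimension $n\ge3$, but our nonlinear argument is specific to $n=3$. It uses the fact that the quintic nonlinearity leaves spare factors to be placed in $L^\infty$. We do not claim the analogue of Theorem~\ref{theo:GWP} for $n\ge4$.
\end{remark}

\end{document}
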